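\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathcal A}
\newcommand{\R}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\sC}{\mathsf C}
\newcommand{\sN}{\mathsf N}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\HN}{HN}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\sd}{sd}
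\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\trd}{trd}

\title{Artin--Schelter regular algebras with a polynomial identity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Artin--Schelter conjectures for algebras with a polynomial identity over a field of characteristic zero.
In every dimension, such a regular algebra is a noetherian domain, is finite over its center, and has Gelfand--Kirillov dimension equal to its global dimension.
\end{abstract}

\maketitle

\section*{Introduction}
We prove that an Artin--Schelter regular algebra which satisfies a polynomial identity (PI) in characteristic zero is a noetherian domain.
The conjectures going back to \cite{AS} predict that every AS-regular algebra of polynomial growth is a noetherian domain whose Gelfand--Kirillov dimension equals its global dimension; see the survey \cite{Ro}.
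In dimension three they follow from the classification \cite{AS,ATV1,ATV2,St}.

The closest earlier result is due to Stafford and Zhang \cite{SZ}, who established the other expected properties for PI algebras that are \emph{assumed} to be noetherian.
This assumption does not follow from the identity and finite global dimension.
The algebra $\kk\langle x,y\rangle/(xy)$ is PI, has global dimension two and Hilbert series $(1-z)^{-2},$ and is neither noetherian nor a domain.
Further non-noetherian algebras that come close to being regular or Calabi--Yau appear in \cite{RS} and \cite{Be}.
We show that for PI algebras the Gorenstein condition excludes such behavior.

\begin{introtheorem}\label{intro-A}
Let $A$ be an AS-regular PI algebra of dimension $d$ over a field of characteristic zero.
Then $A$ is a finite free module over a central polynomial subalgebra in $d$ variables.
It is a noetherian domain and a maximal order, it is Auslander regular and Cohen--Macaulay, and $\operatorname{GKdim}A=d.$
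\end{introtheorem}

The algebra is not assumed to be semiprime, coherent, or generated in degree one.
The center of $A$ is the top Hochschild homology of an invertible bimodule $A_\sigma,$ and we construct central elements by computing this group.
For a prime ideal $P,$ write $Q_P$ for the simple quotient ring of $A/P$ and $C_P$ for the subalgebra of $Q_P$ generated by the reduced traces of elements of $A/P.$

\begin{introtheorem}\label{intro-B}
Let $\kk$ be a finitely generated extension of $\QQ.$
Let $A$ be a finitely generated connected graded PI $\kk$-algebra of global dimension $d<\infty,$ and let $\sigma$ be a graded automorphism with eigenvalues in $\kk.$
Then the classical Krull dimension of $A$ is at most $d.$
Put $Q=\prod Q_P$ and $C=\prod C_P,$ where $P$ runs over the primes with $\dim A/P=d.$
The map
\[
 \HH_d(A/\kk,A_\sigma)\longrightarrow\HH_d(Q/\kk,Q_\sigma)
\]
is injective, and its image is a $C$-submodule.
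\end{introtheorem}

For noetherian PI rings, the bound on the Krull dimension is proved in \cite{GS}.
Hochschild homology is not invariant under nilpotent extensions and does not satisfy excision, so one cannot pass directly from $A$ to its trace rings.
Infinitesimal $K$-theory has both properties \cite{Go,Co,LT}, and, as in \cite{CHSW}, it can be computed by resolving singularities.
To return to Hochschild homology we prove that a Dennis trace vanishes.
This is an analogue of Lenzing's theorem on traces of nilpotent elements \cite{Le}.
Its proof uses reduction modulo $p$ and the ideas behind the cyclotomic trace \cite{BHM} and Kaledin's Cartier isomorphism \cite{Ka}.
We obtain no result in positive characteristic or for algebras without an identity.

Section \ref{sec:dennis} treats the Dennis trace and Section \ref{sec:N} treats infinitesimal $K$-theory.
Theorem \ref{intro-B} is proved in Section \ref{sec:top}, and Theorem \ref{intro-A} in Section \ref{sec:center}.

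\section{Preliminaries}
Throughout, $\kk$ has characteristic zero, and ``affine'' means finitely generated over $\kk.$

\subsection{Regular algebras}
We recall the duality for regular algebras and the theorem of Stafford and Zhang.
Shifts are given by $M(a)_n=M_{n+a}.$
For graded modules, $\Hom$ and $\Ext$ include homogeneous maps of all degrees.

A connected graded algebra $A$ with finite-dimensional components is \emph{AS-regular of dimension $d$ and Gorenstein parameter $\ell$} if it has global dimension $d$ and $\RHom_A(\kk,A)\cong\kk(\ell)[-d]$ on both sides.
We impose no growth condition.
For an automorphism $\sigma$ of a ring $\Lambda,$ let $\Lambda[t;\sigma]$ be the skew polynomial ring with $ta=\sigma(a)t,$ and let $\Lambda_\sigma$ be the bimodule $\Lambda t.$

By \cite[Lemma 1.2]{RRZ}, an AS-regular algebra $A$ has a finite resolution by finitely generated graded free bimodules, and $\RHom_{A^e}(A,A^e)\cong A_\sigma(\ell)[-d]$ for a graded automorphism $\sigma.$
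No noetherian hypothesis is needed here.
In particular, $A$ is finitely presented.
As in \cite{VdB}, for every complex $M$ of graded bimodules we get
\begin{equation}\label{eq:duality}
 \RHom_{A^e}(A,M)\cong A_\sigma\otimes^{\mathbf L}_{A^e}M(\ell)[-d].
\end{equation}
Taking $M=A$ gives an isomorphism of graded modules over the center $Z$ of $A$:
\begin{equation}\label{eq:center}
 \HH_d(A/\kk,A_\sigma)\cong Z(-\ell).
\end{equation}

\begin{theorem}[\cite{SZ}]\label{thm:SZ}
A noetherian connected graded PI algebra of finite global dimension is a domain and a maximal order, and it is Auslander regular and Cohen--Macaulay.
\end{theorem}

\subsection{PI algebras and trace rings}\label{subsec:PI}
We use the following facts about an affine PI algebra $\Lambda$; see \cite{Br} and \cite[Chapter 13]{MR}.
It has finitely many minimal primes, and their intersection is nilpotent.
For every prime $P,$ the ring $Q_P$ is central simple over a finitely generated field $F_P.$
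The classical Krull dimension $\dim\Lambda/P$ equals $\operatorname{trdeg}_\kk F_P.$
The algebra $C_P$ is affine with fraction field $F_P.$
The \emph{trace ring} $T_P=C_P\cdot(\Lambda/P)$ is a finite $C_P$-module, and $\Lambda/P$ contains a nonzero ideal $\mathfrak c$ of $T_P.$
Hence, every nonzero ideal $\mathfrak a$ of $\Lambda/P$ contains a nonzero ideal of $T_P,$ namely $\mathfrak{cac}.$

\subsection{Hochschild homology and the Dennis trace}\label{subsec:HH}
Our reference is \cite{Lo}.
Unless a base is indicated, the cyclic module $\sC(B),$ Hochschild homology $\HH,$ and negative cyclic homology $\HN$ are taken over the prime ring $\ZZ,$ $\QQ,$ or $\FF_p.$

From now until Section \ref{subsec:final}, the field $\kk$ is finitely generated of transcendence degree $\tau$ over $\QQ.$
Let $R$ be essentially smooth of relative dimension $\tau$ over the prime ring, and let $B$ be a flat $R$-algebra.
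The complex $\HH(B,M)$ has a finite filtration with quotients $\Omega^j_R[j]\otimes_R\HH(B/R,M),$ $0\le j\le\tau.$
In particular, if $\HH_i(B/\kk,M)=0$ for $i>m,$ then
\begin{equation}\label{eq:base}
 \HH_{m+\tau}(B,M)\cong\Omega^\tau_\kk\otimes_\kk\HH_m(B/\kk,M).
\end{equation}

For a homomorphism $B\to B'$ and a functor $E,$ we write $E_i(B\to B')$ for the $i$th homotopy group of the cone of $E(B)\to E(B').$
Write the simplices of the classifying space of $\GL_r(B)$ in homogeneous form, and put
\begin{equation}\label{eq:delta}
 \delta[g_0:\dots:g_j]=\tr\bigl(g_j^{-1}g_0\otimes g_0^{-1}g_1\otimes\dots\otimes g_{j-1}^{-1}g_j\bigr)\in\sC_j(B).
\end{equation}
This is a map of cyclic objects.
For $i\ge2,$ the Dennis trace $K_i(B\to B')\to\HH_i(B\to B')$ is the Hurewicz map to the relative homology of $\GL(B)\to\GL(B'),$ followed by $\delta.$
It factors through the Chern character $K\to\HN.$

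Suppose that $B=\Lambda[t;\sigma].$
We call the degree in $t$ the \emph{weight} and denote the component of weight $w$ by a superscript $(w).$
The cyclic module $\sC(B)^{(1)}$ is freely generated by the simplicial module $\sC(\Lambda,\Lambda_\sigma).$
Thus, we have $\HH(B)^{(1)}\simeq\HH(\Lambda,\Lambda_\sigma)\otimes S^1_+$ and a natural equivalence
\begin{equation}\label{eq:iota}
 \iota:\HH(\Lambda,\Lambda_\sigma)[1]\xrightarrow{\ \sim\ }\HN(B)^{(1)}.
\end{equation}
The composite of $\iota$ with $\HN(B)^{(1)}\to\HH(B)^{(1)}$ has a natural retraction.

\section{The Dennis trace and reduction modulo $p$}\label{sec:dennis}
This section shows that finite global dimension forces the Dennis trace to vanish in weight one and in the top degrees.

\subsection{Truncations}
The reduction of a non-noetherian algebra modulo a large prime is controlled only in a bounded range of degrees.
The next lemma gives a weaker bound in all degrees.

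\begin{lemma}\label{lem:line}
Let $A$ be connected graded over a field $\kappa.$
Suppose that $\Tor_j^A(\kappa,\kappa)_{\le L}=0$ for $j>m.$
Then $\Tor_j^A(\kappa,\kappa)_{\le n}=0$ for $j\ge(m+1)(n/L+1).$
\end{lemma}
\begin{proof}
Let $\Lambda_n$ be the triangular matrix algebra $(A_{b-a})_{0\le a\le b\le n}.$
Truncations of the minimal resolution of $\kappa$ are the minimal resolutions of its simple modules.
Hence, its global dimension is the largest $j$ with $\Tor_j^A(\kappa,\kappa)_{\le n}\ne0.$
The algebra $\Lambda_n$ is block triangular with at most $n/L+1$ diagonal blocks $\Lambda_a,$ $a\le L,$ each of global dimension at most $m.$
A triangular ring with two diagonal blocks of global dimensions $m_1$ and $m_2$ has global dimension at most $m_1+m_2+1.$
The assertion follows by induction.
\end{proof}

\subsection{Edgewise subdivision}
We recall the form of the Cartier isomorphism that we need; compare \cite{Ka}.

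Fix a prime $p$ and a generator $\gamma$ of $\ZZ/p,$ and put $N=1+\gamma+\dots+\gamma^{p-1}.$
For a complex $X$ of $\FF_p[\ZZ/p]$-modules, put $\widehat X=X^{\ZZ/p}/NX.$
The edgewise subdivision of a cyclic module $Y$ is a simplicial $\ZZ/p$-module $\sd Y$ with $(\sd Y)_j=Y_{p(j+1)-1}.$
It has the same homology as $Y$ \cite[Section 1]{BHM}.
For an $\FF_p$-algebra $B,$ the module $(\sd\sC(B))_j=\sC_j(B)^{\otimes p}$ is a permutation module.
The map $x\mapsto x^{\otimes p}$ is additive modulo norms and commutes with faces on pure tensors.
It therefore defines a natural isomorphism of complexes
\begin{equation}\label{eq:cartier}
 \sC(B)\xrightarrow{\ \sim\ }\widehat{\sd\sC(B)},
\end{equation}
which multiplies every internal degree by $p.$

\begin{lemma}\label{lem:bounded}
Let $B$ be a nonnegatively graded $\FF_p$-algebra with a graded projective bimodule resolution $P$ such that $(P_j)_{\le n}=0$ for $j>r.$
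Then $\sd\sC(B)_{\le n}$ has no homology above degree $r$ and is equivariantly homotopy equivalent to a bounded complex.
If $B$ and $P$ have a second grading, the same holds for each of its components.
\end{lemma}
\begin{proof}
The assertion about homology is clear.
As in \cite{LiT}, consider the cyclic tensor power
$M\mapsto(M\otimes_B\dots\otimes_BM)\otimes_{B^e}B$
with $p$ factors $M.$
Applied termwise to the simplicial bar resolution, it gives $\sd\sC(B).$
The bar resolution is simplicially homotopy equivalent to the simplicial bimodule associated with $P$ by the Dold--Kan correspondence.
Termwise functors preserve simplicial homotopies.
In internal degrees at most $n,$ the latter simplicial bimodule is degenerate above dimension $r.$
Its cyclic tensor power is then degenerate above dimension $pr,$ so its normalized complex is bounded.
\end{proof}

\begin{lemma}\label{lem:tate}
Let $X$ be a complex of permutation $\FF_p[\ZZ/p]$-modules which is homotopy equivalent to a bounded complex.
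Suppose that $H_j(\widehat X)=0$ for $j\ge i+2.$
Let $x\in X_i$ be an invariant cycle such that $x:\FF_p[i]\to X$ is zero in the derived category of $\FF_p[\ZZ/p].$
Then the class of $x$ in $H_i(\widehat X)$ is zero.
\end{lemma}
\begin{proof}
Write $b$ for the differential of $X.$
Put $\partial_r=1-\gamma$ for even $r$ and $\partial_r=N$ for odd $r.$
For $r\ge1,$ the inclusion of invariants identifies $\widehat X$ with $\ker\partial_r/\operatorname{im}\partial_{r-1}.$
Morphisms from $\FF_p$ to $X$ in the derived category are computed by the product totalization of
$X\xrightarrow{\partial_0}X\xrightarrow{\partial_1}\cdots.$
The sum totalization has the same homology, since both constructions preserve homotopies and they agree on bounded complexes.

Thus, $x$ is the boundary of a finite sequence $(y_0,\dots,y_r)$ with $y_j\in X_{i+1+j}.$
If $r\ge1,$ then $y_r$ defines a cycle of $\widehat X$ of degree at least $i+2.$
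Hence, $y_r=by'+\partial_{r-1}y''$ with $\partial_ry'=0,$ and subtracting a total boundary decreases $r.$
When $r=0,$ the element $y_0$ is invariant and $by_0=x.$
\end{proof}

\subsection{Vanishing of the trace}
We compare two lines: the subdivided Dennis cycle comes from homological degrees at least about $p/D,$ while Lemma \ref{lem:line} leaves no homology above about $p/2D.$

\begin{proposition}\label{prop:dennis}
Let $A$ be an affine connected graded algebra of global dimension at most $m,$ where $m\ge1,$ and let $\sigma$ be a graded automorphism.
Let $A'$ be a finite, possibly empty, product of central simple algebras over finitely generated extensions of $\kk$ of transcendence degree at most $m.$
Let
\[
 \rho:B=A[t;\sigma]\longrightarrow B'=A'[t]
\]
be a $\kk$-algebra homomorphism preserving weights.
Put $e=m+\tau.$
For $i\ge e+1,$ the map $K_i(B\to B')\to\HH_i(B\to B')^{(1)}$ is zero.
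\end{proposition}
\begin{proof}
Take a relative group cycle $(z',z),$ where $z$ is an $(i-1)$-chain of $\GL_r(B)$ and $z'$ is an $i$-chain of $\GL_r(B').$
Besides the weight, $B$ has the \emph{degree} inherited from $A,$ with $\deg t=0.$
Choose $D\ge1$ which bounds the weights of the entries of all matrices $g_a^{-1}g_b,$ where $g_a,g_b$ are vertices of a simplex of $z$ or $z'.$
For $z,$ let $D$ also bound their degrees.
Put
\[
 v=iD,\qquad L=2(m+1)vD.
\]

\emph{Step 1: reduction modulo $p.$}
Choose a smooth finitely generated $\ZZ$-algebra $R$ with fraction field $\kk$ and a $\sigma$-stable finitely generated graded $R$-form $A_R\subset A.$
Choose also a model $A'_R\subset A'$ which is Azumaya over a smooth $R$-algebra.
We may assume that $\rho,z,z'$ are defined over the resulting rings $B_R$ and $B'_R.$
After localizing $R,$ the modules $A_R$ and $\Tor^{A_R}_*(R,R)$ are free in degrees at most $L.$
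Put
\[
 Y=\operatorname{Cone}\bigl(\sC(B_R)^{(1)}_{\le v}\to\sC(B'_R)^{(1)}\bigr).
\]
This is a complex of $R$-modules without $\ZZ$-torsion.
Let $\xi\in H_i(Y)$ be the class of $\delta(z',z)^{(1)}.$
It suffices to show that $\xi$ vanishes after localizing $R.$

By Section \ref{subsec:HH}, the module $H_i(Y)$ is an extension of a finite $R$-module by a quotient $M/M_0.$
Here $M$ is finite over the center of $A'_R$ and $M_0$ is finite over $R.$
By generic freeness \cite[Lemma 8.1]{HR}, we may assume that $H_i(Y)$ is free.

For a large prime $p,$ let $\mathfrak p$ be a minimal prime over $pR$ and let $\kappa=R_{\mathfrak p}/p$ be its residue field.
Denote base change from $R$ to $\kappa$ by a bar, and define $\bar Y$ from $\bar B\to\bar B'$ in the same way as $Y.$
Since Hochschild homology commutes with central localization, $H_i(Y)\otimes_R\kappa$ embeds in $H_i(\bar Y).$
It is therefore enough to prove that the image $\bar\xi\in H_i(\bar Y)$ is zero for all large $p.$

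\emph{Step 2: upper bounds.}
We have $\Tor_j^{\bar A}(\kappa,\kappa)_{\le L}=0$ for $j>m.$
These Tor groups generate the minimal bimodule resolution of $\bar A$ over $\kappa.$
Passing from $\bar A$ to $\bar B$ increases its length, in each range of degrees, by at most one.
Passing from the base $\kappa$ to $\FF_p$ increases it by at most $\tau.$
The algebra $\bar B'$ has a projective bimodule resolution of length $e+1$ over $\FF_p.$
As $v\le L,$ we obtain
\begin{equation}\label{eq:Ybound}
 H_j(\bar Y)=0,\qquad j\ge e+3.
\end{equation}
Put
\[
 X=\operatorname{Cone}\bigl(\sd\sC(\bar B)^{(p)}_{\le pv}\to\sd\sC(\bar B')^{(p)}\bigr).
\]
By \eqref{eq:cartier}, we have $\widehat X\cong\bar Y.$
By Lemmas \ref{lem:line} and \ref{lem:bounded}, the complex $X$ is equivariantly homotopy equivalent to a bounded complex, and
\begin{equation}\label{eq:Xbound}
 H_j(X)=0,\qquad j\ge p/(2D)+e+3.
\end{equation}

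\emph{Step 3: the subdivided cycle.}
For a simplex $s=[g_0:\dots:g_j],$ let $s^p$ be obtained by repeating its list of vertices $p$ times.
The assignment $s\mapsto\delta(s^p)$ is a simplicial map to the invariants of $\sd\sC.$
Expand the trace in \eqref{eq:delta} as a sum over sequences of matrix indices.
The nonperiodic sequences contribute a norm, and the periodic ones contribute the image of $\delta(s)$ under \eqref{eq:cartier}.
Applying this assignment to $(z',z)$ and taking weight $p$ gives an invariant cycle $x\in X_i$ whose class in $H_i(\widehat X)$ is $\bar\xi.$

Let $F\subset\sC(\bar B)^{(p)}_{\le pv}$ be the cyclic submodule generated by the elements $\delta(s^p)^{(p)}$ for the simplices $s$ of $z.$
Define $F'\subset\sC(\bar B')^{(p)}$ in the same way from the simplices of $z'$ and the images of those of $z.$
The modules $F_j$ and $F'_j$ are spanned by elements $\delta[g_{a_0}:\dots:g_{a_j}]^{(p)}$ whose vertices belong to one of these simplices.
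Such an element vanishes if $(j+1)D<p.$
Hence, the complex
\[
 X'=\operatorname{Cone}(\sd F\to\sd F')
\]
has no homology in degrees less than $p/D-1.$
For large $p,$ equation \eqref{eq:Xbound} shows that $X'\to X$ is zero in the derived category of $\FF_p[\ZZ/p].$
The cycle $x$ lies in $X'.$
Since $i+2\ge e+3,$ Lemma \ref{lem:tate} and \eqref{eq:Ybound} give $\bar\xi=0.$
\end{proof}

\section{Infinitesimal $K$-theory of PI algebras}\label{sec:N}
Here we introduce a twisted form $\sN$ of infinitesimal $K$-theory and determine its top homotopy group for an affine PI algebra.
No homological hypothesis on that algebra is needed.

\subsection{The invariant $\sN$}
For a $\QQ$-algebra $\Lambda$ with an automorphism $\sigma,$ let $\widetilde E(\Lambda[t;\sigma])$ be the fiber of $E(\Lambda[t;\sigma])\to E(\Lambda).$
Using nonconnective $K$-theory, define $\sN(\Lambda)$ by the cofiber sequence
\begin{equation}\label{eq:N}
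 \widetilde K(\Lambda[t;\sigma])_\QQ\longrightarrow\widetilde{\HN}(\Lambda[t;\sigma])\longrightarrow\sN(\Lambda).
\end{equation}
The map $\HH(\Lambda,\Lambda_\sigma)[1]\to\sN(\Lambda)$ induced by \eqref{eq:iota} is again denoted by $\iota.$

The fiber of $K_\QQ\to\HN$ is a localizing invariant which takes the same value on a connective DG algebra and on its $H_0.$
It is invariant under nilpotent extensions and satisfies excision \cite{Go,Co}, \cite[Theorem B]{LT}.
Hence, $\sN$ has the following properties for data compatible with $\sigma.$
\begin{enumerate}
\item[(N1)] We have $\sN(\Lambda)\simeq\sN(H_0\Lambda)$ for connective $\Lambda,$ and $\sN(\Lambda)\simeq\sN(\Lambda/I)$ for a nilpotent ideal $I.$
\item[(N2)] If $\Lambda\to\Lambda'$ maps an ideal $J$ isomorphically onto an ideal, then $\sN$ takes the square formed by $\Lambda,\Lambda',\Lambda/J,\Lambda'/J$ to a cartesian square.
\item[(N3)] For an invariant idempotent $\epsilon,$ there is a fiber sequence $\sN(\epsilon\Lambda\epsilon)\to\sN(\Lambda)\to\sN(\Lambda/\Lambda\epsilon\Lambda).$
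\end{enumerate}
For (N3), the quotient of $\Perf(\Lambda)$ by $\Perf(\epsilon\Lambda\epsilon)$ is generated by a connective DG algebra with $H_0=\Lambda/\Lambda\epsilon\Lambda,$ and likewise for $\Lambda[t;\sigma].$

\begin{lemma}\label{lem:regular}
Let $\Lambda$ be noetherian of finite global dimension and of flat dimension at most $e$ over $\Lambda\otimes_\QQ\Lambda^{\mathrm{op}}.$
Then $\sN_i(\Lambda)=0$ for $i>e+1,$ and
\[
 \sN_{e+1}(\Lambda)=\bigoplus_{w>0}\HH_{e+1}(\Lambda[t;\sigma])^{(w)}.
\]
The map $\iota$ identifies $\HH_e(\Lambda,\Lambda_\sigma)$ with the summand of weight one.
If $Q$ is the localization of $\Lambda$ at a $\sigma$-stable set of central regular elements, then $\sN_{e+1}(\Lambda)\to\sN_{e+1}(Q)$ is injective.
\end{lemma}
\begin{proof}
Put $B=\Lambda[t;\sigma].$
By \cite[Theorem 7]{Qu}, we have $\widetilde K(B)=0.$
The bimodule $B$ has flat dimension at most $e+1.$
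Thus, $\HN_i(B)$ vanishes for $i>e+1$ and equals $\HH_i(B)$ for $i=e+1.$
This proves the first assertions.
The functor $\HH_{e+1}(B,-)$ is left exact, and $\HH(B,Q[t;\sigma])\simeq\HH(Q[t;\sigma])$ because $Q[t;\sigma]$ is an Ore localization of $B.$
This gives injectivity.
\end{proof}

\subsection{Equivariant descent}
We extend the blow-up argument of \cite{KST} and \cite[Appendix A]{LT} to the twisted setting.
Some care is needed because a scheme need not have an open cover by $\sigma$-stable affines.

Let $G$ be a linear algebraic group in which the powers of $\sigma\in G(\kk)$ are dense.
Assume that every representation of $G$ is triangular in some basis.
By a \emph{$G$-scheme} we mean a $G$-stable closed subscheme $X\subset V'\times\PP(V),$ where $V$ and $V'$ are representations.
This class is closed under equivariant finite covers, projective bundles, and blow-ups.

For a DG category $\mathcal C$ with an automorphism $\sigma,$ let $\mathcal C[t;\sigma]$ have the same objects and the morphism complexes $\bigoplus_{n\ge0}\Hom(E,\sigma^nE').$
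This construction preserves fully faithful functors and Verdier quotients by invariant subcategories.
Formula \eqref{eq:N} thus extends to a localizing invariant of categories with an automorphism.
For an equivariant connective quasi-coherent DG algebra $\A$ on $X,$ let $\sN(X,\A)$ be its value on perfect $\A$-modules.

Choose triangular coordinates on $\PP(V),$ so that $\sigma x_j\in\kk^*x_j+\langle x_0,\dots,x_{j-1}\rangle.$
Put
\[
 W_j=\bigcap_{n\in\ZZ}\{\sigma^nx_j\ne0\}\subset X,\qquad W_I=\bigcap_{j\in I}W_j.
\]
These are $\sigma$-stable affine schemes, obtained by localizing affine open subsets of $X.$
We claim that
\begin{equation}\label{eq:cech}
 \sN(X,\A)\simeq\operatorname*{holim}_{I\ne\varnothing}\sN(\A(W_I)).
\end{equation}
Let $U_j$ be the invariant open set on which $(x_0,\dots,x_j)\ne0.$
The flat map $W_j\to U_j$ is an isomorphism over $U_j\setminus U_{j-1}.$
It therefore identifies the categories of perfect complexes supported on that set \cite[Theorem 2.6.3]{TT}.
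Hence, the square formed by $U_j,U_{j-1},W_j,$ and $W_j\cap U_{j-1}$ gives a cartesian square for $\sN.$
This remains true after intersecting with any $W_I,$ and induction on $j$ proves \eqref{eq:cech}.
Consequently, (N1)--(N3) also hold for sheaves of algebras.

\begin{lemma}\label{lem:descent}
Let $\A$ be a coherent equivariant algebra on a $G$-scheme $X,$ and let $Y\subset X$ be a $G$-stable closed subscheme.
Suppose that either
\begin{enumerate}
\item[(a)] $X'=X$ and $\A\to\A'$ is an equivariant map of coherent algebras which is an isomorphism outside $Y$; or
\item[(b)] $f:X'\to X$ is the blow-up of $Y$ and $\A'=f^*\A.$
\end{enumerate}
Let $Y'$ be the inverse image of $Y.$
Then the square formed by $\sN(X,\A),$ $\sN(X',\A'),$ $\sN(Y,\A|_Y),$ and $\sN(Y',\A'|_{Y'})$ is cartesian.
\end{lemma}
\begin{proof}
(a) Let $\mathcal I$ be the ideal of $Y.$
By the Artin--Rees lemma, $\mathcal I^n\A$ embeds in $\A'$ for large $n.$
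Its image contains $\mathcal I^{n'}\A'$ for large $n'.$
Apply (N2) to this common ideal and (N1) to the two quotients.

(b) Write $Y$ as the zero scheme of an invariant section of an equivariant bundle $\mathcal V$ of rank $r.$
Let $\widetilde Y$ be the derived zero scheme, $\widetilde X\subset\PP(\mathcal V)$ its derived blow-up, and $E\to\widetilde Y$ the exceptional divisor.
By \cite[Theorems B and C]{Kh}, the quotients $\Perf(\widetilde X)/\Perf(X)$ and $\Perf(E)/\Perf(\widetilde Y)$ have semiorthogonal decompositions into copies of $\Perf(\widetilde Y),$ embedded by $\cO_E(-j)$ for $1\le j<r.$
These decompositions are equivariant and linear over $X,$ so they pass to $\A$-modules.
The derived restriction of $\cO_E(-j)$ to $E$ is an extension of $\cO_E(-j)$ by $\cO_E(1-j)[1].$
Thus, restriction acts on $\sN$ of the two quotients by a unitriangular matrix, and the derived blow-up square is cartesian.

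By (N1), we may replace all algebras in that square by their $H_0.$
Finally, $X'$ is a closed subscheme of the truncation of $\widetilde X,$ and they agree outside the inverse image of $Y.$
Part (a) on $\PP(\mathcal V)$ completes the proof.
\end{proof}

\subsection{Regular models}
We obtain an equivariant order of finite global dimension from a partial desingularization of the scheme of representations.

\begin{lemma}\label{lem:model}
Let $X$ be a normal $G$-scheme of dimension $m$ whose components are permuted transitively.
Let $\A$ be a torsion-free coherent equivariant algebra whose generic fibers are central simple over the function fields.
There are a sequence of equivariant blow-ups $f:X'\to X$ with nowhere dense centers, a torsion-free coherent equivariant algebra $\R$ on $X',$ and an invariant idempotent $\epsilon\in\Gamma(\R)$ such that:
\begin{enumerate}
\item[(a)] there is an equivariant map $f^*\A\to\epsilon\R\epsilon$ which is generically an isomorphism, and $\R\epsilon\R=\R$ generically;
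\item[(b)] every nonzero ring $\R(W_I)$ satisfies the hypotheses of Lemma \ref{lem:regular} with $e=m+\tau.$
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n$ be the degree of the generic fibers.
In the affine $X$-scheme of algebra maps $\A\to M_n(\cO),$ let $H$ be the closure of the generic fibers.
It carries commuting actions of $G$ and $\PGL_n.$
Its $\PGL_n$-invariant functions are generated by reduced traces \cite{Pr}, which lie in $\cO_X$ by normality.
Thus, $X$ is the good moduli space of $[H/\PGL_n],$ and this stack agrees with $X$ over the Azumaya locus.

By the form of Kirwan's theorem in \cite[Theorem 2.11]{ER}, a canonical sequence of saturated blow-ups makes all stabilizers finite and induces blow-ups of the moduli spaces.
Next apply functorial resolution of singularities.
Both steps are $G$-equivariant.
We obtain a smooth Deligne--Mumford stack $\mathcal X=[H'/\PGL_n]$ of dimension $m.$
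Its coarse space $\pi:\mathcal X\to X'$ is obtained from $X$ by equivariant blow-ups.

The stack $\mathcal X$ has a tautological Azumaya algebra $\mathcal E$ which receives a map from $\A.$
Choose a representation of $\PGL_n$ that has a trivial summand and contains every irreducible representation of every stabilizer.
Let $\mathcal V$ be the associated bundle, and put
\[
 \R=\pi_*(\mathcal E\otimes\mathcal End\,\mathcal V).
\]
The trivial summand defines $\epsilon$ with $\epsilon\R\epsilon=\pi_*\mathcal E,$ which gives (a).

Over an affine open $U\subset X',$ the sheaf $\mathcal E\otimes\mathcal V$ is a projective generator for quasi-coherent $\mathcal E$-modules.
Since $\mathcal X$ is smooth and $\pi_*$ is exact, the ring $\Lambda=\R(U)$ has global dimension at most $m.$
It is finite over an affine central subring.
Every simple $\Lambda\otimes_\kk\Lambda^{\mathrm{op}}$-module is therefore a summand of $\Hom_\kk(S,S')$ for simple modules $S,S'.$
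The Hochschild cohomology of this bimodule is $\Ext_\Lambda(S,S'),$ so $\Lambda$ has bimodule dimension at most $m$ over $\kk.$
Its bimodule dimension over $\QQ$ is then at most $m+\tau.$
Localization gives (b).
\end{proof}

\subsection{The top homotopy group}
We combine excision for trace rings with the regular models.

\begin{proposition}\label{prop:top}
Let $\Lambda$ be an affine PI algebra with a rational action of $G$ and $\dim\Lambda\le m.$
Put $e=m+\tau,$ $Q=\prod Q_P,$ and $C=\prod C_P,$ where $\dim\Lambda/P=m.$
Then:
\begin{enumerate}
\item[(a)] $\sN_i(\Lambda)=0$ for $i>e+1$;
\item[(b)] the map $\sN_{e+1}(\Lambda)\to\sN_{e+1}(Q)$ is injective;
\item[(c)] the set $\Theta=\{\theta\in\HH_e(Q,Q_\sigma):\iota\theta\in\sN_{e+1}(\Lambda)\}$ is a $C$-submodule.
It is nonzero if $\sigma=1$ and $Q\ne0.$
\end{enumerate}
\end{proposition}
\begin{proof}
We argue by induction on $m,$ proving (a) also for coherent equivariant algebras on $G$-schemes with support of dimension at most $m.$
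By induction, $\sN_i$ vanishes for $i\ge e+1$ on objects of either kind of dimension less than $m.$
For $m=0$ these objects are zero.
Hence, an application of (N2), (N3), or Lemma \ref{lem:descent} in which the quotients have dimension less than $m$ does not change $\sN_i$ for $i\ge e+1.$
We make a sequence of such replacements.

By (N1), we may assume that $\Lambda$ is semiprime.
For $\dim\Lambda/P=m,$ the intersection of the other minimal primes embeds as a nonzero ideal in $\Lambda/P.$
Let $J_P$ be the largest ideal of $T_P$ contained in it.
It is nonzero by Section \ref{subsec:PI}.
Then $J=\bigoplus J_P$ is a $G$-stable ideal of both $\Lambda$ and $T=\prod T_P,$ and both quotients have dimension less than $m.$
We replace $\Lambda$ by $T,$ which is a coherent algebra on $\Spec C.$

Now consider any coherent equivariant algebra $\A$ with support of dimension at most $m.$
Divide by its nilradical.
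For each prime of dimension $m,$ normalize its support in the center of its simple quotient ring, and adjoin the structure sheaf of this normalization to the image of $\A.$
By Lemma \ref{lem:descent}(a), we may replace $\A$ by the product of these algebras.
Treating each orbit of components separately, we are in the situation of Lemma \ref{lem:model}.
Lemma \ref{lem:descent}(b), Lemma \ref{lem:descent}(a), and (N3) allow us to replace $\A$ successively by $f^*\A,$ $\epsilon\R\epsilon,$ and $\R.$
The generic algebra is replaced by a Morita equivalent algebra $Q',$ with the same center and the same groups $\sN_i$ and $\HH_i.$

Lemma \ref{lem:regular} and \eqref{eq:cech} now prove (a).
Every nonempty $W_I$ contains all generic points of $X'.$
Thus, the same two statements give
\[
 \sN_{e+1}(X',\R)=\bigcap_{W_j\ne\varnothing}\sN_{e+1}(\R(W_j))\subset\sN_{e+1}(Q').
\]
This proves (b).
Taking weight one identifies $\Theta$ with the intersection of the groups $\HH_e(\R(W_j),\R(W_j)_\sigma).$
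Each of them is a $C$-module, through left multiplication on the coefficient bimodule.
This proves the first part of (c).
If $\sigma=1,$ then $\Theta$ contains the image of $\HH_e(T),$ and hence that of $\HH_e(C).$
The latter spans $\HH_e(Q)\cong\prod\Omega^e_{F_P/\QQ}$ over $\prod F_P.$
\end{proof}

\section{Top Hochschild homology}\label{sec:top}
We use the vanishing of the Dennis trace to transfer Proposition \ref{prop:top} from $\sN$ to Hochschild homology.

\begin{proof}[Proof of Theorem \ref{intro-B}]
We may assume that $d\ge1.$
Let $G$ be the Zariski closure of the powers of $\sigma$ in the group of graded automorphisms of $A.$
Since the eigenvalues of $\sigma$ lie in $\kk,$ all representations of $G$ are triangular.
Put $m=\max(d,\dim A)$ and $B=A[t;\sigma],$ and use the notation $e,Q,C,\Theta$ of Proposition \ref{prop:top}.
We claim that the natural map
\begin{equation}\label{eq:theta}
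 \HH_e(A,A_\sigma)\longrightarrow\Theta
\end{equation}
is bijective.

Let $x$ belong to its kernel.
By Proposition \ref{prop:top}(b), the element $\iota x\in\widetilde{\HN}_{e+1}(B)$ vanishes in $\sN_{e+1}(A).$
By \eqref{eq:N}, it comes from $K_{e+1}(B)_\QQ.$
Proposition \ref{prop:dennis}, with $A'=0$ and $i=e+2,$ shows that its image in $\HH_{e+1}(B)^{(1)}$ is zero.
The retraction following \eqref{eq:iota} gives $x=0.$

For surjectivity, let $A'$ be the product of the factors of $Q$ that are preserved by $\sigma$ and whose centers are fixed pointwise.
For central $c\in Q,$ the element $c-\sigma(c)$ annihilates $\HH(Q,Q_\sigma).$
Hence, we have $\HH(Q,Q_\sigma)\simeq\HH(A',A'_\sigma).$
By the Skolem--Noether theorem, $B'=A'[t;\sigma]$ is a polynomial ring over $A'$ in a central variable of weight one.

Take $\theta\in\Theta.$
The image of $\iota\theta$ in $\widetilde{\HN}_{e+1}(B\to B')$ vanishes in $\sN_{e+1}(A\to A').$
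It therefore comes from $K_{e+1}(B\to B')_\QQ.$
By Proposition \ref{prop:dennis}, it vanishes in $\HH_{e+1}(B\to B')^{(1)}.$
The natural retraction shows that $\theta$ vanishes in the cone of $\HH(A,A_\sigma)\to\HH(A',A'_\sigma).$
Thus, $\theta$ comes from $\HH_e(A,A_\sigma),$ and \eqref{eq:theta} is bijective.

The minimal bimodule resolution of $A$ has length $d,$ so $\HH_i(A)=0$ for $i>d+\tau.$
If $\dim A>d,$ then \eqref{eq:theta} with $\sigma=1$ contradicts Proposition \ref{prop:top}(c).
Hence, $m=d.$
The remaining assertions follow from \eqref{eq:theta}, Proposition \ref{prop:top}(c), and \eqref{eq:base}.
\end{proof}

\section{The center and the noetherian property}\label{sec:center}
We first find a prime quotient of $A$ that is finite over the center of $A,$ and then show that this quotient is $A$ itself.
Until Section \ref{subsec:final}, let $A$ be an AS-regular PI algebra of dimension $d\ge1,$ and assume that the automorphism $\sigma$ in \eqref{eq:duality} has eigenvalues in $\kk.$
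Differential forms in this section are relative to $\kk.$

\subsection{The center}
By \eqref{eq:center}, the $Z$-module $\HH_d(A/\kk,A_\sigma)$ is free on an element $\eta$ of degree $\ell.$

\begin{proposition}\label{prop:center}
There is a graded prime $P$ with $\dim A/P=d$ such that $\sigma$ preserves $P,$ acts on $Q_P$ by an inner automorphism, and $\eta$ has nonzero image in $\HH_d(Q_P/\kk,(Q_P)_\sigma).$
Moreover, $A/P$ is a finite faithful module over a graded polynomial subalgebra $S=\kk[y_1,\dots,y_d]\subset Z.$
\end{proposition}
\begin{proof}
As in Section \ref{sec:top}, only the factors $Q_P$ on which $\sigma$ is inner contribute to $\HH_d(Q/\kk,Q_\sigma).$
Each contributes a one-dimensional space over $F_P.$
By Theorem \ref{intro-B}, the module $Z\eta$ embeds as a $C$-submodule of their sum.
In particular, it is the direct sum of its projections.
The connected graded algebra $Z$ has no nontrivial idempotents, so exactly one projection is nonzero.
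Let $P$ be the corresponding prime.
It is minimal and hence graded.

The map $Z\to F_P$ is injective, and $C_P\eta\subset Z\eta$ shows that its image contains $C_P.$
We may thus regard $C_P$ as an affine graded subalgebra of $Z.$
Take for $S$ a graded Noether normalization of $C_P.$
Then $A/P\subset T_P$ is finite over $S.$
\end{proof}

\subsection{An integral trace}
We use $\eta$ to construct a functional on $A/P$ with values in regular forms.

\begin{lemma}\label{lem:functional}
There is a nonzero homogeneous $S$-linear map $A/P\to\Omega^d_S$ of degree $\ell.$
\end{lemma}
\begin{proof}
Put $F=F_P,$ and choose $u\in Q_P^*$ with $\sigma(a)=uau^{-1}.$
The bimodule map $A_\sigma\to Q_P,$ $at\mapsto au,$ sends $\eta$ to a nonzero element
$\theta_u\in\HH_d(Q_P/\kk)\cong\Omega^d_F.$
Define
\[
 \lambda(a)=\trd(au^{-1})\,\theta_u\in\Omega^d_F,\qquad a\in A/P.
\]
Replacing $u$ by $cu$ multiplies $\theta_u$ by $c,$ so $\lambda$ does not depend on $u.$
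The grading automorphisms commute with $\sigma$ and therefore permute the choices of $u.$
It follows that $\lambda$ is homogeneous of degree $\deg\eta=\ell.$

Let $O\subset F$ be a discrete valuation ring lying over a height one prime of $S.$
We claim that $\lambda(a)\in\Omega^d_O.$
Let $n$ be the degree of $Q_P.$
Choose a finite extension $F'/F$ which splits $Q_P$ and contains an $n$th root of the reduced norm of $u.$
Let $O'\subset F'$ be a valuation ring over $O.$
The definition of $\lambda$ commutes with this extension, so we may assume that $\det u=1.$

The order $O'\cdot(A/P)\subset M_n(F')$ is normalized by $u.$
Hence, the tensors $u^j\otimes u^{-j},$ $j\in\ZZ,$ are bounded.
Since $\det u=1,$ the matrices $u^j$ are bounded as well.
Thus, $A/P$ and $u^{\pm1}$ lie in one maximal order, which we identify with $M_n(O').$
By naturality, $\theta_u$ comes from $\HH_d(M_n(O')/\kk)=\Omega^d_{O'}.$
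Also, $\trd(au^{-1})\in O'.$
Therefore, $\lambda(a)$ is regular on $O'.$
A top form of order $v$ on $O$ has order $rv+r-1$ on $O',$ where $r$ is the ramification index.
This proves the claim.

Compose $\lambda$ with the trace $\Omega^d_F\to\Omega^d_{\operatorname{Frac}S}.$
By the claim, the resulting forms are regular at all height one primes of $S,$ so they lie in $\Omega^d_S.$
The composite is nonzero because $A/P$ spans $Q_P$ over $\operatorname{Frac}S$ and both traces are surjective.
\end{proof}

\begin{lemma}\label{lem:dual}
Let $M$ be a graded right $A$-module which is finite over $S.$
There are isomorphisms of graded vector spaces
\[
 \Ext^i_A(M,A)\cong\Ext^i_S(M,\Omega^d_S)(\ell),\qquad i\ge0.
\]
\end{lemma}
\begin{proof}
Put $\Gamma=A\otimes_\kk S$ and $s=\sum\deg y_j,$ so that $\Omega^d_S\cong S(-s).$
Regard $M$ as a $\Gamma$-module through the multiplication map $\Gamma\to A.$
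The algebra $\Gamma$ is a polynomial ring over $A$ in the central variables $1\otimes y_j-y_j\otimes1,$ which annihilate $M.$
The Koszul complex gives
\[
 \RHom_\Gamma(M,\Gamma)\cong\RHom_A(M,A)(s)[-d].
\]
On the other hand, $M$ is perfect over $S.$
Writing $M^\vee=\RHom_S(M,S)$ and using \eqref{eq:duality}, we obtain
\[
 \RHom_\Gamma(M,\Gamma)\cong\RHom_{A^e}(A,M^\vee\otimes_\kk A)\cong M^\vee(\ell)[-d].
\]
Comparing the two expressions proves the lemma.
\end{proof}

\subsection{Noetherian property}\label{subsec:final}
We now allow an arbitrary field $\kk$ of characteristic zero.

\begin{proof}[Proof of Theorem \ref{intro-A}]
The case $d=0$ is trivial.
Since $A$ is finitely presented, it is obtained by extension of scalars from a connected graded algebra over a finitely generated subfield.
That algebra is again PI and AS-regular.
After a finite extension, we may assume that the eigenvalues of $\sigma$ lie in the ground field.
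The properties of being finite over the center and of having Gelfand--Kirillov dimension $d$ are unaffected by field extensions.
To establish them, we may therefore use the results of this section.

Let $P$ and $S$ be as in Proposition \ref{prop:center}.
By Lemmas \ref{lem:functional} and \ref{lem:dual}, there is a nonzero map of right modules $\varphi:A/P\to A$ of degree zero.
The element $\varphi(1)$ is a nonzero scalar and $\varphi(1)P=0.$
Hence, $P=0.$
Thus, $A$ is finite over $S,$ and $\operatorname{GKdim}A=d.$

Return to the original field.
The algebra $A$ is finite over its center, which is affine of dimension $d$ by the Artin--Tate lemma.
Let $S$ be a graded Noether normalization of the center.
The proof of Lemma \ref{lem:dual} is valid over any field.
Applied to $M=A,$ it gives $\Ext^i_S(A,S)=0$ for $i>0,$ so $A$ is a finite free $S$-module.
In particular, $A$ is noetherian on both sides.
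Theorem \ref{thm:SZ} gives the remaining assertions.
\end{proof}

\begin{thebibliography}{CHSW}

\bibitem[AS]{AS} M. Artin, W. Schelter, \emph{Graded algebras of global dimension 3}, Adv. Math. 66 (1987).

\bibitem[ATV1]{ATV1} M. Artin, J. Tate, M. Van den Bergh, \emph{Some algebras associated to automorphisms of elliptic curves}, The Grothendieck Festschrift I, Birkh\"auser, 1990.

\bibitem[ATV2]{ATV2} M. Artin, J. Tate, M. Van den Bergh, \emph{Modules over regular algebras of dimension 3}, Invent. Math. 106 (1991).

\bibitem[Be]{Be} C. Beil, \emph{Noetherian criteria for dimer algebras}, arXiv:1805.08047.

\bibitem[BHM]{BHM} M. B\"okstedt, W.-C. Hsiang, I. Madsen, \emph{The cyclotomic trace and algebraic $K$-theory of spaces}, Invent. Math. 111 (1993).

\bibitem[Br]{Br} A. Braun, \emph{The nilpotency of the radical in a finitely generated PI ring}, J. Algebra 89 (1984).

\bibitem[Co]{Co} G. Corti\~nas, \emph{The obstruction to excision in $K$-theory and in cyclic homology}, Invent. Math. 164 (2006).

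\bibitem[CHSW]{CHSW} G. Corti\~nas, C. Haesemeyer, M. Schlichting, C. Weibel, \emph{Cyclic homology, cdh-cohomology and negative $K$-theory}, Ann. of Math. 167 (2008).

\bibitem[ER]{ER} D. Edidin, D. Rydh, \emph{Canonical reduction of stabilizers for Artin stacks with good moduli spaces}, Duke Math. J. 170 (2021).

\bibitem[GS]{GS} K. Goodearl, L. Small, \emph{Krull versus global dimension in Noetherian P.I. rings}, Proc. Amer. Math. Soc. 92 (1984).

\bibitem[Go]{Go} T. Goodwillie, \emph{Relative algebraic $K$-theory and cyclic homology}, Ann. of Math. 124 (1986).

\bibitem[HR]{HR} M. Hochster, J. Roberts, \emph{Rings of invariants of reductive groups acting on regular rings are Cohen--Macaulay}, Adv. Math. 13 (1974).

\bibitem[Ka]{Ka} D. Kaledin, \emph{Non-commutative Hodge-to-de Rham degeneration via the method of Deligne--Illusie}, Pure Appl. Math. Q. 4 (2008).

\bibitem[KST]{KST} M. Kerz, F. Strunk, G. Tamme, \emph{Algebraic $K$-theory and descent for blow-ups}, Invent. Math. 211 (2018).

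\bibitem[Kh]{Kh} A. Khan, \emph{Algebraic $K$-theory of quasi-smooth blow-ups and cdh descent}, Ann. H. Lebesgue 3 (2020).

\bibitem[LT]{LT} M. Land, G. Tamme, \emph{On the $K$-theory of pullbacks}, Ann. of Math. 190 (2019).

\bibitem[Le]{Le} H. Lenzing, \emph{Nilpotente Elemente in Ringen von endlicher globaler Dimension}, Math. Z. 108 (1969).

\bibitem[LiT]{LiT} R. Lipshitz, D. Treumann, \emph{Noncommutative Hodge-to-de Rham spectral sequence and the Heegaard Floer homology of double covers}, J. Eur. Math. Soc. 18 (2016).

\bibitem[Lo]{Lo} J.-L. Loday, \emph{Cyclic homology}, 2nd ed., Springer, 1998.

\bibitem[MR]{MR} J. McConnell, J. Robson, \emph{Noncommutative Noetherian rings}, revised ed., Amer. Math. Soc., 2001.

\bibitem[Pr]{Pr} C. Procesi, \emph{The invariant theory of $n\times n$ matrices}, Adv. Math. 19 (1976).

\bibitem[Qu]{Qu} D. Quillen, \emph{Higher algebraic $K$-theory I}, Lecture Notes in Math. 341, Springer, 1973.

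\bibitem[RRZ]{RRZ} M. Reyes, D. Rogalski, J. J. Zhang, \emph{Skew Calabi--Yau algebras and homological identities}, Adv. Math. 264 (2014).

\bibitem[Ro]{Ro} D. Rogalski, \emph{Artin--Schelter regular algebras}, arXiv:2307.03174.

\bibitem[RS]{RS} D. Rogalski, S. Sierra, \emph{Some projective surfaces of GK-dimension 4}, Compos. Math. 148 (2012).

\bibitem[SZ]{SZ} J. T. Stafford, J. J. Zhang, \emph{Homological properties of (graded) Noetherian PI rings}, J. Algebra 168 (1994).

\bibitem[St]{St} D. Stephenson, \emph{Artin--Schelter regular algebras of global dimension three}, J. Algebra 183 (1996); \emph{Algebras associated to elliptic curves}, Trans. Amer. Math. Soc. 349 (1997).

\bibitem[TT]{TT} R. Thomason, T. Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser, 1990.

\bibitem[VdB]{VdB} M. Van den Bergh, \emph{A relation between Hochschild homology and cohomology for Gorenstein rings}, Proc. Amer. Math. Soc. 126 (1998); erratum, 130 (2002).

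\end{thebibliography}
\end{document}
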